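\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\vc}[1]{\mathbf{#1}}
\newcommand{\tn}[1]{\mathbb{#1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vm}{\vc{m}}
\newcommand{\vv}{\vc{v}}
\newcommand{\vw}{\vc{w}}
\newcommand{\vf}{\vc{f}}
\newcommand{\vq}{\vc{q}}
\newcommand{\ve}{\vc{e}}
\newcommand{\vph}{\boldsymbol{\varphi}}
\newcommand{\vps}{\boldsymbol{\psi}}
\newcommand{\RR}{\mathfrak{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\I}{\tn{I}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\bProof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\par\rightline{Q.E.D.}\medskip}

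\title{The threshold $\gamma=9/8$ for the barotropic Navier--Stokes system with slip boundary conditions in time dependent domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the compressible Navier--Stokes system with pressure $p(\vr)\sim\vr^\gamma$ in a moving three-dimensional domain with slip boundary conditions. For $\gamma>9/8$, global weak solutions exist for all finite energy data and are sequentially stable. The threshold for stability is sharp: it fails for every $1<\gamma<9/8$. In this lower range we construct, for all smooth compatible data without vacuum, infinitely many global renormalized weak solutions with bounded energy and finite dissipation. They satisfy the energy equality except for a jump at the initial time. It follows that for some finite energy data there is more than one weak solution obeying the energy equality.
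\end{abstract}

\section{Introduction}

A viscous gas in a container with moving walls is described, in the barotropic regime, by the equations
\begin{equation}\label{i1}
\partial_t\vr+\Div(\vr\vu)=0,\qquad \partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\Div\tn{S}(\nabla\vu)
\end{equation}
for the density $\vr$ and the velocity $\vu$, where
\[
\tn{S}(\nabla\vu)=\mu\Big(\nabla\vu+\nabla^t\vu-\frac23\Div\vu\,\I\Big)+\eta\Div\vu\,\I,\qquad \mu>0,\ \eta\ge0 .
\]
The container moves with the flow $\vc{X}$ of a given field $\vc{V}$. We write $\Omega_t=\vc{X}(t,\Omega_0)$, $\Gamma_t=\partial\Omega_t$ and $Q_T=\{(t,x): 0<t<T,\ x\in\Omega_t\}$. We impose the \emph{complete slip} conditions and the initial conditions
\begin{equation}\label{i2}
(\vu-\vc{V})\cdot\vc{n}|_{\Gamma_t}=0,\qquad [\tn{S}\vc{n}]_{\rm tan}|_{\Gamma_t}=0,\qquad \vr(0,\cdot)=\vr_0,\qquad (\vr\vu)(0,\cdot)=\vm_0 .
\end{equation}

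The theory of weak solutions depends on the growth exponent $\gamma$ of the pressure. On fixed domains, existence was proved by Lions \cite{LI} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. Moving domains were treated for $\gamma>3/2$ in \cite{FeNeSt} (no-slip) and by Feireisl, Kreml, Ne\v casov\'a, Neustupa and Stebel \cite{FKNNS} (slip). The energy inequality for the latter solutions is in \cite{KNP}. Two recent preprints go below $3/2$. Hong, Peng and Zhu \cite{HPZ} reach $\gamma>4/3$ on the torus and announce the same range for fixed smooth domains. Liu and Zhang \cite{LZ} reach $\gamma>9/8$ in the whole space. For $\gamma>1$ there are generalized solutions with an additional Reynolds stress, see \cite{AFN}.

We have two goals. The first is to solve (\ref{i1}), (\ref{i2}) for all $\gamma>9/8$. The second is to go below this exponent. We show that the compactness theorem behind the existence theory is \emph{false} for $1<\gamma<9/8$, and that the mechanism of its failure produces global weak solutions in the energy class.

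Heuristically, a blob of gas of mass and radius $\ell$, travelling with speed $\ell^{-1/2}$, has kinetic energy and dissipation rate of order one. It takes a force $\ell^{2-2\gamma}$ to hold the blob together, and a flow of bounded energy can supply a force $\ell^{-1/4}$ but no more. The proofs consist of the following steps.
\begin{enumerate}
\item For $\gamma>9/8$, a projected form of Serre's determinant inequality \cite{Ser} bounds the momentum in $L^2(H^{-s})$ with $s<1$, and this bound gives compactness in the interior. Both ideas are due to Liu and Zhang \cite{LZ}. We prove a local version that allows source terms and an anisotropic pressure.
\item We apply this version up to the moving boundary, by reflection in suitable coordinates.
\item For $\gamma<9/8$, we focus a positive Reynolds stress into short pulses on a finite hierarchy of scales, storing the momentum between pulses in dense blobs. The last pulse is strong enough to confine a blob of the above kind. This is the main new construction.
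\item Iterating, we turn the whole Reynolds stress into kinetic energy. The use of subsolutions goes back to De Lellis and Sz\'ekelyhidi \cite{DS}, concentrated and travelling densities to \cite{MS}, \cite{BCD}, and concentration in time to Cheskidov and Luo \cite{CL}. Time pulses are also used in the recent preprint \cite{Rest} on non-uniqueness for (\ref{i1}). Our concern is to stay in the energy class up to the sharp exponent.
\end{enumerate}

Section \ref{m} contains the weak formulation and the main results. Sections \ref{u} and \ref{s} deal with $\gamma>9/8$, Sections \ref{b} and \ref{c} with $\gamma<9/8$. What remains open is listed in Section \ref{d}.

\section{Preliminaries, weak formulation, main results}\label{m}

Throughout, $\Omega_0\subset R^3$ is a bounded domain of class $C^{2+\nu}$ and $\vc{V}\in C^1([0,T];C^3_c(R^3;R^3))$. The pressure $p\in C[0,\infty)\cap C^1(0,\infty)$ satisfies
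\begin{equation}\label{m0}
p(0)=0,\qquad p'>0,\qquad \lim_{\vr\to\infty}p'(\vr)/\vr^{\gamma-1}=p_\infty>0,
\end{equation}
and the data satisfy
\begin{equation}\label{m1}
0\le\vr_0\in L^\gamma(\Omega_0),\quad \vr_0\not\equiv0,\quad \vm_0=0\ \mbox{a.a. on }\{\vr_0=0\},\quad |\vm_0|^2/\vr_0\in L^1(\Omega_0).
\end{equation}
Apart from the range of $\gamma$, these are the hypotheses of \cite{FKNNS}. As in the proof given there, we omit boundary friction and external forces. We set
\[
\vm=\vr\vu,\qquad \Pi=\vr\vu\otimes\vu+p(\vr)\I-\tn{S}(\nabla\vu),\qquad P(\vr)=\vr\int_1^\vr \frac{p(z)}{z^2}\,{\rm d}z .
\]

A \emph{weak solution} is a pair $(\vr,\vu)$ with the following properties. The density is non-negative and vanishes outside $Q_T$, the condition $(\vu-\vc{V})\cdot\vc{n}=0$ holds on $\Gamma_t$ for a.a. $t$, and
\begin{equation}\label{m2}
\operatorname*{ess\,sup}_{0<t<T}\int_{\Omega_t}\big(\vr|\vu|^2+p(\vr)\big)\,{\rm d}x+\|\vu\|^2_{L^2(0,T;H^1(R^3))}<\infty .
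\end{equation}
The renormalized equation of continuity
\begin{equation}\label{m3}
\int_{Q_T}\Big(b(\vr)(\partial_t\varphi+\vu\cdot\nabla\varphi)+\big(b(\vr)-\vr b'(\vr)\big)\Div\vu\,\varphi\Big)=-\int_{\Omega_0}b(\vr_0)\varphi(0,\cdot)
\end{equation}
holds for all $\varphi\in C^1_c([0,T)\times R^3)$, both for $b(\vr)=\vr$ and for all $b\in C^1[0,\infty)$ with $b(0)=0$ and $b'$ compactly supported. Finally,
\begin{equation}\label{m4}
\int_{Q_T}\big(\vm\cdot\partial_t\vph+\Pi:\nabla\vph\big)=-\int_{\Omega_0}\vm_0\cdot\vph(0,\cdot)
\end{equation}
for all $\vph\in C^1_c([0,T)\times R^3;R^3)$ with $\vph\cdot\vc{n}|_{\Gamma_t}=0$. For the time-continuous representatives of $\vr$ and $\vm$, this gives the identities required in \cite{FKNNS}.

The energy balance is expressed through
\begin{equation}\label{m5}
\E(\tau)=\int_{\Omega_\tau}\Big(\frac12\vr|\vu|^2+P(\vr)-\vm\cdot\vc{V}\Big)+\int_{Q_\tau}\Big(\tn{S}(\nabla\vu):\nabla\vu+\vm\cdot\partial_t\vc{V}+\Pi:\nabla\vc{V}\Big).
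\end{equation}
We denote by $\E_0$ the first integral evaluated on the initial data. The \emph{energy inequality} reads $\E(\tau)\le\E_0$ for a.a. $\tau$.

\begin{Theorem}\label{T1}
Let $\gamma>9/8$.
\begin{itemize}
\item[(i)] For all data (\ref{m1}) there is a weak solution on $(0,T)$ satisfying the energy inequality.
\item[(ii)] Let $(\vr_n,\vu_n)$ be weak solutions for which (\ref{m2}) is bounded uniformly and whose initial data converge in $L^1(\Omega_0)$. Then a subsequence converges to a weak solution, $\vr_n$ strongly in $L^\gamma(Q_T)$ and $\vu_n$ weakly in $L^2(0,T;H^1)$.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{T2}
Let $1<\gamma<9/8$. Let $\vc{V}$, $\vr_0$, $\vu_0$ be smooth, with $\vr_0>0$ on $\Ov{\Omega}_0$ and $(\vu_0-\vc{V}(0,\cdot))\cdot\vc{n}|_{\Gamma_0}=0$, and let $\vm_0=\vr_0\vu_0$. For every sufficiently large $\Lambda$, the following holds.
\begin{itemize}
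\item[(i)] There are infinitely many weak solutions on $(0,T)$ with $\E(\tau)=\E_0+\Lambda$ for a.a. $\tau$.
\item[(ii)] Two distinct ones coincide for $t\le T/2$.
\item[(iii)] A sequence of them, with (\ref{m2}) bounded uniformly, converges strongly in $L^\infty(0,T;L^\gamma)\times L^2(0,T;H^1)$ to a pair that is smooth in $Q_T$ and violates the momentum equation at some time $t>T/2$.
\end{itemize}
\end{Theorem}

For a.a. $t_0\in(0,T/2)$, these solutions satisfy the energy \emph{equality} as solutions of the initial value problem on $(t_0,T)$. Thus (ii) gives non-uniqueness in the class of finite energy renormalized weak solutions. Likewise, (iii) shows that Theorem \ref{T1}(ii) fails below $9/8$ even for sequences satisfying the energy equality.

Below, $B_r$ is the ball of radius $r$ centred at the origin. The function $\phi(x)=c\exp(-1/(1-|x|^2))$ is the standard mollifier supported in $\Ov{B}_1$, and $f_h=f*h^{-3}\phi(\cdot/h)$ is the mollification in space. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

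\section{Approximation and uniform bounds}\label{u}

In this section and the next, $\gamma>9/8$.

\subsection{Artificial pressure}

By \cite[Theorem 2.1]{FKNNS} and \cite[Theorem 3.1]{KNP}, statement (i) of Theorem \ref{T1} holds for exponents larger than $3/2$. (The test functions there are smooth; see the end of Section \ref{u2} for $C^1$ fields.) We apply this result to the pressure $p(\vr)+\delta_n\vr^\beta$, where $\beta=\gamma+3$ and $\delta_n\to0$, with the data
\[
\vr_{0,n}=\min\{\vr_0,\delta_n^{-1/(2\beta)}\},\qquad \vm_{0,n}=(\vr_{0,n}/\vr_0)\vm_0 .
\]
These data converge in $L^1$, and their energies converge to $\E_0$.

Put $\pi_n=p(\vr_n)+\delta_n\vr_n^\beta$. The energy inequality, conservation of mass, Gronwall's lemma and the generalized Korn inequality \cite[Theorem 10.17]{FN}, valid for $\gamma>1$, give
\begin{equation}\label{u1}
\operatorname*{ess\,sup}_{t}\int_{\Omega_t}\big(\vr_n|\vu_n|^2+\vr_n^\gamma+\pi_n\big)+\|\vu_n\|^2_{L^2(0,T;H^1(R^3))}\le c .
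\end{equation}
Here $\vu_n$ has been extended from $\Omega_t$ by means of $\vc{X}$ and a fixed extension operator. The Korn constant is uniform in $t$ because nearby domains are related by maps that are $C^1$-close to the identity.

In case (ii) of Theorem \ref{T1}, we have (\ref{u1}) with $\delta_n=0$. We treat both cases together and drop the index $n$ until Section \ref{s}. Introduce the $4\times4$ matrix
\[
\tn{A}=\vr(1,\vu)\otimes(1,\vu)+{\rm diag}\big(0,(\pi+1)\I\big)\ge0,
\]
and let $D=\nabla_{t,x}$. The balances of mass and momentum say that
\begin{equation}\label{uA}
\int_{Q_T}\tn{A}:D\vps=\int_{Q_T}\tn{S}:\nabla\vph\quad\mbox{for }\vps=(\psi_0,\vph)\in C_c^1((0,T)\times R^3;R^4),\ \ \vph\cdot\vc{n}|_{\Gamma_t}=0 .
\end{equation}

\subsection{Pressure near the boundary}\label{u2}

We use a test function depending on the distance to the boundary, in the spirit of \cite{FeNeSt}. Let $\dd_0$ be a $C^2$ defining function of $\Omega_0$, positive inside, and let $\dd(t,\vc{X}(t,x))=\dd_0(x)$. Then $\dd$ is of class $C^2$ in $(t,x)$, $\partial_t\dd+\vc{V}\cdot\nabla\dd=0$, and $\nabla\dd\ne0$ on $\Gamma_t$.

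For small $h$, take $G\in C^1$ with $G(0)=0$, $0\le G'\le h^{-1/2}$, $G'=h^{-1/2}$ on $[0,h]$ and $G'=0$ on $[2h,\infty)$. Use $\vps=\zeta(t)G(\dd)D\dd$ in (\ref{uA}), where $0\le\zeta\in C_c^\infty(0,T)$. We have
\[
\tn{A}:D\vps\ge\zeta G'(\dd)\,\pi|\nabla\dd|^2-c|\tn{A}|,
\]
and $D\vps$ is bounded in $L^2(Q_T)$. Hence
\begin{equation}\label{u3}
\int_{\{0<\dd<h\}}\zeta\,\pi\le c(\zeta)\sqrt h .
\end{equation}

The same argument explains why $C^1$ test functions are admissible for the solutions of \cite{FKNNS}. These are limits of solutions to penalized problems in a ball, where every $C^1_c$ field may be used and the penalty term drops out if $\vph\cdot\vc{n}|_{\Gamma_t}=0$. The class of test functions is narrowed there only because the pressure is not controlled near $\Gamma_t$. Extend $G$ as an odd function and cut $\vps$ off near the boundary of the ball. Since $\vps$ vanishes on $\Gamma_t$, we get (\ref{u3}) on both sides of $\Gamma_t$, uniformly in all penalization parameters. The limit passages of \cite{FKNNS} therefore apply to every tangential $C^1$ field.

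\subsection{Fundamental lemma}

The following is a local variant of the momentum estimate of \cite{LZ}.

\begin{Lemma}\label{L1}
Let $\tn{A}=\sigma(1,\vw)\otimes(1,\vw)+{\rm diag}(0,\tn{P})$, $\tn{T}$ and $\vc{g}$ be supported in $\{|t|+|x|\le C_0\}$. Assume that $\sigma\ge0$, $C_0\tn{P}\ge(\sigma+\sigma^\gamma)\I$, and
\[
\Div_{t,x}\tn{A}=(0,\Div\tn{T})+\vc{g}\ \mbox{ in }\mathcal{D}'(R^4),\qquad \|\tn{A}\|_{L^\infty(L^1)}+\|\tn{T}\|_{L^2(L^2)}+\|\vc{g}\|_{L^2(L^1)}\le C_0 .
\]
Then $\|\sigma\vw\|_{L^2(R;H^{-s}(R^3))}\le c(C_0,\gamma)$ for some $s=s(\gamma)\in(0,1)$.
\end{Lemma}

\bProof
\emph{Step 1.} Let $A\ge0$, $H$, $\vc{k}$ be smooth fields supported in a fixed ball of $R^3$, with $\Div A=\Div H+\vc{k}$. We claim that, for small $\ep>0$,
\begin{equation}\label{u4}
Z:=\int(\det A)^{1/2}\le c(\ep)\big(\|\vc{k}\|_{L^1}+\|H\|_{H^{1/2+\ep}}\big)^{3/2}.
\end{equation}
We follow \cite{Ser} and assume $Z>0$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vil}, there is a convex function $\psi$ with $|\nabla\psi|\le1$ whose pointwise Hessian has determinant $|B_1|(\det A)^{1/2}/Z$ a.a. on $\{\det A>0\}$. The singular part of the Hessian is non-negative, so the inequality between the arithmetic and geometric means gives
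\[
Z^{2/3}\le c\int A:\nabla^2\psi=-c\int(\Div H+\vc{k})\cdot\nabla\psi .
\]
By convexity, $\nabla\psi$ is bounded in $L^\infty\cap BV_{\rm loc}\subset H^{1/2-\ep}_{\rm loc}$. This proves (\ref{u4}).

\emph{Step 2.} For $v\in B_1$, put $f^v(y)=\int f(t,y+tv)\,{\rm d}t$. Its Fourier transform is $\hat f(-v\cdot\xi,\xi)$, and
\[
\int_{B_1}|\hat f(-v\cdot\xi,\xi)|^2\,{\rm d}v\le\frac{c}{|\xi|}\int_R|\hat f(\tau,\xi)|^2\,{\rm d}\tau .
\]
Since also $\|\tn{T}^v\|_{L^2}\le c$, we get $\int_{B_1}\|\tn{T}^v\|_{H^{1/2}}^2\,{\rm d}v\le c$. For $0<h<1$, let
\[
A_v=\big[\big(\sigma(\vw-v)\otimes(\vw-v)+\tn{P}\big)^v\big]_{2h}.
\]
Testing the equation with $(-v\cdot\vph,\vph)(x-tv)$ shows that $\Div A_v-\Div(\tn{T}^v)_{2h}$ is bounded in $L^1$. Thus (\ref{u4}) yields
\begin{equation}\label{u5}
\int_{B_1}\int(\det A_v)^{1/2}\,{\rm d}y\,{\rm d}v\le c(\ep)h^{-2\ep}.
\end{equation}
Set $\Theta(t,x)=\int_{B_1}(\tr A_v(x-tv))^{1/2}\,{\rm d}v$. By Jensen's inequality, $((\sigma_h)^\gamma)^v\le c\lambda_{\min}(A_v)$. Moreover, $\lambda_{\min}(A)(\tr A)^{1/2}\le(3\det A)^{1/2}$. Therefore
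\begin{equation}\label{u6}
\int_{R^4}(\sigma_h)^\gamma\,\Theta\le c(\ep)h^{-2\ep}.
\end{equation}

\emph{Step 3.} Write $\vm=\sigma\vw$. We integrate the mollified momentum equation along the line through $(t,x)$ with velocity $v$. Using $\tn{P}\ge c\sigma\I$, we obtain
\[
|\vm_h(t,x)|\le\frac ch\tr A_v(x-tv)+c\int\big(h^{-1}|\tn{T}|+|\vc{g}|\big)_{2h}\big(t',x+(t'-t)v\big)\,{\rm d}t' .
\]
For $q=1,2$ we have $\int_{B_1}|f|_{2h}(x+\tau v)\,{\rm d}v\le c(h+|\tau|)^{-3/q}\|f\|_{L^q}$. By Young's inequality for convolutions, the average in $v$ of the last term is at most $h^{-2}k(t)$ with $\|k\|_{L^2}\le c$. Taking square roots and averaging, we find
\begin{equation}\label{u7}
|\vm_h|^{1/2}\le c\,h^{-1/2}\Theta+\big(h^{-2}k(t)\big)^{1/2}.
\end{equation}

\emph{Step 4.} We have $|\vm_h|^2\le\sigma_he_h$, where $e=\sigma|\vw|^2$ satisfies $\int e_h\,{\rm d}x\le c$ and $e_h\le ch^{-3}$. Split $\int_{R^4}|\vm_h|^2$ into three parts.
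\begin{itemize}
\item The set $\{\sigma_h\le K\}$ contributes at most $cK$.
\item The set $\{\sigma_h>K,\ |\vm_h|\le4h^{-2}k\}$ contributes at most $ch^{-2}K^{(1-\gamma)/2}$, since $\int_{\{\sigma_h>K\}}|\vm_h|\,{\rm d}x\le cK^{(1-\gamma)/2}$.
\item On the remaining set, (\ref{u7}) gives $|\vm_h|^2\le c(\sigma_hh^{-3})^{3/4}h^{-1/2}\Theta$. By (\ref{u6}), it contributes at most $cK^{3/4-\gamma}h^{-11/4-2\ep}$.
\end{itemize}
With $K=h^{\ep-2}$, this gives
\[
h^2\int_{R^4}|\vm_h|^2\le c\Big(h^{\ep}+h^{(2-\ep)(\gamma-1)/2}+h^{2\gamma-9/4-\ep(\gamma+5/4)}\Big).
\]
As $\gamma>9/8$, all three exponents are positive for small $\ep$. Summation over dyadic $h$ completes the proof.
\qed

\subsection{Kinetic energy up to the boundary}\label{uk}

Let $0<t_0<T$ and $x_0\in\Gamma_{t_0}$. Near $(t_0,x_0)$ there is a $C^2$ diffeomorphism $\Psi(t,x)=(t,\Phi(t,x))$ with
\begin{equation}\label{u8}
\Phi^3=\dd,\qquad \nabla\Phi^i\cdot\nabla\dd=0\ \mbox{ on }\Gamma_t,\quad i=1,2 .
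\end{equation}
Indeed, start from any $C^2$ coordinates $(t,y_1,y_2,y_3)$ with $y_3=\dd$. Let $a_i(t,y_1,y_2)$ be the boundary value of $\nabla y_i\cdot\nabla\dd/|\nabla\dd|^2$, which is $C^1$, and set
\[
\Phi^i=y_i-y_3\int a_i\big((t,y_1,y_2)-y_3\xi\big)\phi(\xi)\,{\rm d}\xi .
\]
After an integration by parts in $\xi$, each first derivative of the last term is an integral of $a_i((t,y_1,y_2)-y_3\xi)$ against a fixed smooth kernel. Hence $\Phi^i\in C^2$, and (\ref{u8}) holds.

Let $\zeta\ge0$ be a cut-off function supported in this chart. By (\ref{u8}), the field $\vps=\zeta\,D\Psi^t\,(\vc{h}\circ\Psi)$ is admissible in (\ref{uA}) whenever $\vc{h}=(h_0,\dots,h_3)$ satisfies $h_3=0$ on $\{z_3=0\}$. Put $\mathcal{J}=|\det\nabla\Phi|$ and, as functions of $(t,z)=\Psi(t,x)$,
\[
\sigma=\frac{\zeta\vr}{\mathcal{J}},\qquad \vw=\partial_t\Phi+\nabla\Phi\,\vu,\qquad \tn{P}=\frac{\zeta(\pi+1)}{\mathcal{J}}\nabla\Phi\,\nabla\Phi^t,\qquad \tn{T}=\frac{\zeta}{\mathcal{J}}\nabla\Phi\,\tn{S}\,\nabla\Phi^t .
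\]
These quantities satisfy the equation of Lemma \ref{L1} in $\{z_3>0\}$, tested with any such $\vc{h}$. The terms in which the derivative falls on $\zeta D\Psi$ form $\vc{g}$, so $|\vc{g}|\le c(|\tn{A}|+|\tn{S}|)$.

Extend all scalars, vectors and tensors by the reflection $O$ in $\{z_3=0\}$. For an arbitrary $\vc{h}$, the last component of $\vc{h}+O\vc{h}\circ O$ vanishes on this plane. Hence the extended fields solve the equation in $R^4$, and Lemma \ref{L1} bounds $\sigma\vw$ in $L^2(H^{-s})$. On the plane we have $w_3=(\vu-\vc{V})\cdot\nabla\dd=0$. So the extended $\vw$, cut off outside the support of $\sigma$, is bounded in $L^2(H^1)$. At interior points we take $\Psi={\rm id}$ and get
\begin{equation}\label{u9}
\|\zeta\vm\|_{L^2(0,T;H^{-s})}\le c(\zeta)\qquad\mbox{for }0\le\zeta\in C_c^\infty(Q_T).
\end{equation}

If $f\in L^1\cap H^{-1}$, $g\in H^1$ and $fg\in L^1$, then $\langle f,g\rangle=\int fg$; to see this, truncate and mollify $g$. We apply this to $\sigma\vw$ and $\vw^K=(1-K/|\vw|)_+\vw$. At times when $\|\vw\|_{H^1}^2\le K$,
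\[
\|\vw^K\|_{L^2}\le K^{-2}\|\vw\|_{L^6}^3\le cK^{-1}\|\vw\|_{H^1},\qquad\mbox{so}\qquad \|\vw^K\|_{H^s}\le cK^{s-1}\|\vw\|_{H^1}.
\]
The other times form a set of measure at most $c/K$, on which we use the energy bound. Thus $\int_{\{|\vw|>2K\}}\sigma|\vw|^2\le cK^{s-1}$. A finite covering, together with (\ref{u1}) near $t=0$ and $t=T$, gives
\begin{equation}\label{u10}
\lim_{K\to\infty}\ \sup_n\int_{Q_T\cap\{|\vu_n|>K\}}\vr_n|\vu_n|^2=0 .
\end{equation}

\section{Limit passage}\label{s}

Given (\ref{u3}), (\ref{u9}) and (\ref{u10}), the argument follows \cite{FNP} and \cite{LZ}. We pass to subsequences freely. Weak limits of $\vr_n$, $\vu_n$, $\vm_n$ are denoted by $\vr$, $\vu$, $\vm$, and other weak limits by a bar.

\subsection{Convective term}

The sequence $\vc{U}_n=(\vr_n,\vm_n)$ is bounded in $L^{2\gamma/(\gamma+1)}$. Locally in $Q_T$, its time derivative is bounded in $L^2(H^{-3})$. Let $\vc{b}_K$ be the projection onto $\Ov{B}_K$. Since $\vc{b}_K(\vu_n)$ is bounded in $L^\infty\cap L^2(H^1)$, we have $\Ov{\vc{U}\otimes\vc{b}_K(\vu)}=\vc{U}\otimes\Ov{\vc{b}_K(\vu)}$, see \cite[Lemma 5.1]{LI}. By (\ref{u10}) we may let $K\to\infty$. This gives
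\[
\vm=\vr\vu,\qquad \vr_n\vu_n\otimes\vu_n\to\vr\vu\otimes\vu\ \mbox{ weakly in }L^1(Q_T).
\]
After increasing $s<1$, (\ref{u9}) and the Aubin--Lions lemma also give $\zeta\vm_n\to\zeta\vm$ strongly in $L^2(H^{-s})$.

\subsection{Pressure estimates and the effective viscous flux}

Let $\mathcal{A}=\nabla\Delta^{-1}$, $\mathcal{R}=\nabla\mathcal{A}$, $q=3/(1-s)$, and $\mathcal{C}[\vu,f]=(\mathcal{R}f)\vu-\mathcal{A}\Div(f\vu)$. The commutator estimate \cite[Theorem 10.28]{FN} and the Sobolev embedding give
\begin{equation}\label{s1}
\|\mathcal{C}[\vu,f]\|_{H^s}\le c\|\vu\|_{H^1}\|f\|_{L^q},\qquad \|\mathcal{A}g\|_{H^s_{\rm loc}}\le c\|g\|_{L^{2q/(q+2)}} .
\end{equation}
Suppose $f$ is bounded, compactly supported in $Q_T$, and $\partial_tf+\Div(f\vu)=g\in L^2$. Then
\begin{equation}\label{s2}
\begin{split}
\int\zeta(\pi f-\tn{S}:\mathcal{R}f)={}&-\int\Big(\partial_t\zeta\,\vm+(\vm\otimes\vu+\pi\I-\tn{S})\nabla\zeta\Big)\cdot\mathcal{A}f\\
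&-\int_0^T\big\langle\zeta\vm,\ \mathcal{C}[\vu,f]+\mathcal{A}g\big\rangle\,{\rm d}t .
\end{split}
\end{equation}
To prove this, test the momentum equation with $\zeta\mathcal{A}f_h$. By Friedrichs' lemma, $\partial_tf_h+\Div(f_h\vu)\to g$ in $L^2(L^{2q/(q+2)})$. So (\ref{u9}) and (\ref{s1}) allow us to let $h\to0$.

Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. Let $0\le\xi\in C_c^\infty(Q_T)$ equal one on the support of $\zeta$. Take $f=\xi T_k((1+\vr_n)^{1/q}-1)$ in (\ref{s2}). By (\ref{m3}), $f$ and $g$ are bounded in $L^\infty(L^q)$ and $L^2(L^{2q/(q+2)})$, uniformly in $k$ and $n$. As $q>3$, $\mathcal{A}f$ is bounded too. Hence $\int\zeta\pi_n\vr_n^{1/q}\le c(\zeta)$. Together with (\ref{u1}) and (\ref{u3}), this shows that $\pi_n$ is equi-integrable in the whole of $Q_T$ and that $\delta_n\vr_n^\beta\to0$ in $L^1(Q_T)$. The limit therefore satisfies (\ref{m4}), and so (\ref{s2}), with the pressure $\Ov{p(\vr)}$.

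Next take $f_n=\xi T_k(\vr_n)$. It converges to $f=\xi\Ov{T_k(\vr)}$ in $C_{\rm weak}([0,T];L^q)$. Thus $\mathcal{A}f_n$ converges locally uniformly, and $f_n$, $\mathcal{R}f_n$ converge in $L^2(H^{-1}_{\rm loc})$. It follows that $f$ solves the transport equation with the weak limit of the sources $g_n$, and that $\mathcal{C}[\vu_n,f_n]\to\mathcal{C}[\vu,f]$ weakly in $L^2(H^s)$. So the right-hand side of (\ref{s2}) converges to its counterpart for the limit. Since
\[
\int\zeta\,\tn{S}:\mathcal{R}f=\Big(\frac43\mu+\eta\Big)\int\zeta f\Div\vu+2\mu\int\nabla\zeta\cdot(f\I-\mathcal{R}f)\vu,
\]
we arrive at
\begin{equation}\label{s3}
\Ov{p(\vr)T_k(\vr)}-\Ov{p(\vr)}\ \Ov{T_k(\vr)}=\Big(\frac43\mu+\eta\Big)\Big(\Ov{T_k(\vr)\Div\vu}-\Ov{T_k(\vr)}\Div\vu\Big)\quad\mbox{a.a. in }Q_T .
\end{equation}

\subsection{Strong convergence of the density}

Let $Y$, $Y'$ be independent and distributed according to the Young measure of $\vr_n$ at $(t,x)$. The left-hand side of (\ref{s3}) equals
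\[
\tfrac12\tn{E}\big[(p(Y)-p(Y'))(T_k(Y)-T_k(Y'))\big].
\]
It is non-negative and, by (\ref{m0}), at least $c^{-1}\tn{E}|T_k(Y)-\Ov{T_k(\vr)}|^{\gamma+1}-c$. The integral of the right-hand side is at most $c\big(\int\tn{E}|T_k(Y)-\Ov{T_k(\vr)}|^2\big)^{1/2}$. Absorbing this term and letting $k\to\infty$, we get $\int_{Q_T}\tn{E}|Y-\vr|^{\gamma+1}<\infty$. In particular,
\[
\sup_k\limsup_{n\to\infty}\|T_k(\vr_n)-T_k(\vr)\|_{L^{\gamma+1}}<\infty .
\]
Since $\gamma+1>2$, this bound implies that the limit is a renormalized solution, see \cite[Lemma 3.8]{FN}. The initial condition is included by extending $(\vr_n,\vu_n)$ as $(\vr_{0,n},0)$ for $t<0$.

The function $L_k(z)=z\int_1^zT_k(y)y^{-2}{\rm d}y$ is admissible in (\ref{m3}) by approximation. Using the sign in (\ref{s3}), we find for a.a. $\tau$
\[
\int_{\Omega_\tau}\Big(\Ov{L_k(\vr)}-L_k(\vr)\Big)\le\int_{Q_\tau}\Big(T_k(\vr)-\Ov{T_k(\vr)}\Big)\Div\vu .
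\]
The bracket on the right tends to zero pointwise and is dominated by $\tn{E}|Y-\vr|\in L^2$. Hence $\Ov{\vr\log\vr}=\vr\log\vr$, and $\vr_n\to\vr$ in measure. By equi-integrability, $\vr_n\to\vr$ in $L^\gamma(Q_T)$ and $\Ov{p(\vr)}=p(\vr)$.

Finally, we integrate the approximate energy inequality against a non-negative function of $\tau$. The dissipation is weakly lower semicontinuous and all other terms converge. Theorem \ref{T1} is proved.

\section{Concentration of kinetic energy}\label{b}

From now on $1<\gamma<9/8$. The aim of this section is the following building block. Inequality (\ref{b2}) says that the stress $\tn{K}$ dominates the pressure and the viscous stress created by the perturbation.

\begin{Proposition}\label{P1}
For every $\vartheta>0$ there is $c_0>0$ with the following property. For every $\ep>0$ there are smooth $\sigma>0$, $\vv$ and a continuous symmetric $\tn{K}$, with $(\sigma-1,\vv,\tn{K})$ compactly supported in $(0,1)\times B_1$, such that
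\begin{gather}
\partial_t\sigma+\Div(\sigma\vv)=0,\qquad \partial_t(\sigma\vv)+\Div(\sigma\vv\otimes\vv+\tn{K})=0,\label{b1}\\
\tn{K}\ge\big(\ep^{-1}W-\tfrac12\big)\I,\qquad\mbox{where } W=(\sigma-1)_+^\gamma+|\vv|+|\nabla\vv|,\label{b2}\\
\sup_t\int\big(\sigma|\vv|^2+|\tn{K}|\big)\,{\rm d}x\le\vartheta,\qquad \iint|\nabla\vv|^2\le\ep,\qquad \iint\sigma v_1^2\ge c_0 .\label{b3}
\end{gather}
\end{Proposition}

\subsection{Positive stresses with prescribed divergence}

Call $\vf$ \emph{equilibrated} if $\int\vf=\int x\times\vf=0$. On a bounded Lipschitz domain there is a bounded linear operator $\mathcal{S}$, from equilibrated fields in $L^4$ to symmetric fields in $W^{1,4}_0\subset C$, with $\Div\mathcal{S}\vf=\vf$. Indeed, using the Bogovskii operator twice, write $f_i=\partial_jA_{ij}$ and $A_{ij}-A_{ji}=\partial_kB_{ijk}$ with $B_{ijk}=-B_{jik}\in W_0^{2,4}$. Then put
\[
(\mathcal{S}\vf)_{ij}=A_{ij}-\tfrac12\partial_k(B_{ijk}-B_{ikj}-B_{jki}).
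\]

Fix a radial function $0\le\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_{3/2}$, and let $\tn{D}(x)=x\otimes x/|x|^4$.

\begin{Lemma}\label{L2}
Let $\vf$ and $g\ge0$ be continuous and supported in $B_d$, with $\vf$ equilibrated. Put $F=\|\vf\|_{L^1}+\|g\|_{L^1}$. There is a continuous symmetric field $\tn{K}[\vf,g]$, supported in $\Ov{B}_{2d}$, with
\[
\Div\tn{K}[\vf,g]=-\vf,\qquad \tn{K}[\vf,g]\ge1_{B_d}\,\tn{D}*g-cFd^{-2}\,\I,\qquad \|\tn{K}[\vf,g]\|_{L^1}\le cFd .
\]
It depends continuously on $(\vf,g)$ in the uniform norm.
\end{Lemma}

\bProof
By scaling we may take $d=1$. For a function $h$ on the unit sphere, integration in polar coordinates gives $\Div(h(x/|x|)\tn{D})=\delta_0\int_{S^2}h(\omega)\,\omega\,{\rm d}\omega$. Consequently,
\[
\tn{K}_1(x)=\int\tn{D}(x-y)\Big(g(y)+|\vf(y)|-\frac3{4\pi}\vf(y)\cdot\frac{x-y}{|x-y|}\Big){\rm d}y
\]
satisfies $\Div\tn{K}_1=-\vf$ and $\tn{K}_1\ge\tn{D}*g$. The field $\tn{K}_1\nabla\chi=\Div(\chi\tn{K}_1)+\vf$ is equilibrated and bounded by $cF$. Take $\tn{K}[\vf,g]=\chi\tn{K}_1-\mathcal{S}(\tn{K}_1\nabla\chi)$, with the operator $\mathcal{S}$ of $B_2$.
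\qed

Let $\ve_1,\dots,\ve_6$ be the three coordinate vectors and their opposites. The next lemma produces a positive stress that pushes six small masses outwards.

\begin{Lemma}\label{L3}
There is $k_0>0$ with the following property. Let $\nu_1,\dots,\nu_6$ be smooth probability densities, with $\nu_i$ supported within distance $\delta d\le d$ of $10d\,\ve_i$. Then there is a continuous field $\tn{K}_0\ge0$, supported in $\Ov{B}_{11d}$, such that
\[
\tn{K}_0\ge\I\ \mbox{ on }B_d,\qquad \|\tn{K}_0\|_{L^1}\le cd^3,\qquad \Big\|\Div\tn{K}_0+k_0d^2\sum_i\nu_i\ve_i\Big\|_{L^1}\le c\,\delta d^2 .
\]
The field $\Div\tn{K}_0$ is smooth, and both $\tn{K}_0$ and $\Div\tn{K}_0$ depend continuously on the $\nu_i$.
\end{Lemma}

\bProof
Let $d=1$ and $\chi_i(z)=\chi(z)(1+\frac3{10}\ve_i\cdot z)\ge\frac25\chi(z)$. Superposing uniaxial stresses on segments, we set
\[
\tn{K}_0=\sum_i\iint\chi_i(z)\nu_i(y)\,(y-z)\otimes(y-z)\int_0^1\delta_{y+s(z-y)}\,{\rm d}s\,{\rm d}z\,{\rm d}y .
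\]
This measure has the density
\[
\sum_i\int\nu_i(y)\,(x-y)\otimes(x-y)\int_1^\infty\chi_i(y+s(x-y))s^3\,{\rm d}s\,{\rm d}y .
\]
The kernel is $O(|x-y|^{-2})$, so the density is continuous. On $B_1$ it is bounded below by a fixed positive multiple of $\I$, because there $|x-y+10\ve_i|\le2$. Moreover,
\[
\Div\tn{K}_0(x)=\sum_i\Big(\chi_i(x)\int(y-x)\nu_i(y)\,{\rm d}y-\nu_i(x)\int(x-z)\chi_i(z)\,{\rm d}z\Big).
\]
Now $\sum_i\chi_i(x)(10\ve_i-x)=0$, and $\int(10\ve_i-z)\chi_i\,{\rm d}z=\ve_i\int(10-\frac3{10}z_1^2)\chi\,{\rm d}z$. The claim follows after multiplying $\tn{K}_0$ by a constant.
\qed

\subsection{A hierarchy of pulses}

We turn to the proof of Proposition \ref{P1}. Put $\kappa=(9-8\gamma)/100$ and fix an integer $N$ with $\frac25(1-\kappa)^{1-N}\ge1/\kappa$. Constants $c$ depend only on $\gamma$. We use two small parameters: $\theta$ is chosen first, depending on $\gamma$ and $\vartheta$, and $a$ is chosen last. Define
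\[
d_0=1,\quad d_1=a^{2/5},\quad d_j=d_{j-1}^{1/(1-\kappa)}\ \ (2\le j\le N),\quad d_{N+1}=\frac{d_N}{100},\qquad \tau_j=a\,d_j^3 .
\]
The choice of $N$ ensures that $a\ge d_N^\kappa$.

We define \emph{nodes} $\alpha=(t_\alpha,x_\alpha)$ of levels $0,\dots,N+1$.
\begin{itemize}
\item The nodes of level $0$ are $(6al,0)$, with integers $1\le l\le1/(12a)$.
\item For $1\le j\le N$, a node $\alpha$ of level $j-1$ has $\lfloor(d_{j-1}/(200d_j))^3\rfloor$ children. Their positions lie within $d_{j-1}/2$ of $x_\alpha$ and are at least $50d_j$ apart. Their times lie within $\tau_{j-1}/4$ of $t_\alpha$ and are at least $4\tau_j$ apart.
\item A node of level $N$ has a single child, with the same time and position.
\end{itemize}
The number of nodes of level $j$ is comparable to $1/\tau_j$. At each level $j\ge1$, the intervals $\{|t-t_\alpha|<2\tau_j\}$ are pairwise disjoint, and so are the cylinders
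\[
Z_\alpha=\{|t-t_\alpha|\le2a,\ |x-x_\alpha|<25d_j\}.
\]
The time of any descendant of a node $\alpha$ of level $j$ is within $\tau_j/2$ of $t_\alpha$.

Let $0\le\omega\le1$ be smooth and even, equal to one on $[-1,1]$ and supported in $[-2,2]$. When we discuss a single node of level $j\ge1$, we move it to the origin and write $d=d_j$. Its \emph{pulse} $b^+$ and the compensating profile $b^-$ are
\begin{align*}
j=1:&\qquad b^+=\theta d^{-3}\omega(t/\tau_1)+d^\kappa a\,\omega(t/a)\,(t^2+\tau_1^2)^{-1/2},&& b^-={\rm const}\cdot\omega(t/a),\\
j\ge2:&\qquad b^+=\theta^jd^{-3}\omega(t/\tau_j),&& b^-=8\theta^jd_{j-1}^{-3}\,\omega(8t/\tau_{j-1}).
\end{align*}
The constant is chosen so that $\int b^-=\int b^+$; it is at most $c\theta$. In both cases $b^+-b^-$ is even with zero mean. So it equals $\ddot Y$ for a compactly supported $Y$, and $|\dot Y|\le c\theta^ja$.

Put $G_\alpha=b^+(t)1_{B_d}(x)$, and let $H_j$ be $\frac12$ plus the sum of $G_\alpha$ over all nodes of levels $1,\dots,j$. The function $H_{j-1}$ is the stress available to the nodes of level $j$. We have
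\begin{equation}\label{b4}
\sum_\alpha\int G_\alpha(t,x)\,{\rm d}x\le c\theta+c\,d_1^\kappa|\log d_1|\le c\theta\qquad\mbox{for all }t .
\end{equation}

For a node of level $j\ge2$, put $\tau=\tau_{j-1}/4$. Let $\lambda(t)\in[\tau,a]$ be a smooth function equal to $\tau$ for $|t|\le\tau$, equal to $a$ for $|t|\ge a$, and comparable to $|t|$ in between, with $|\dot\lambda|+\lambda|\ddot\lambda|\le c$. We claim that, on $Z_\alpha$,
\begin{equation}\label{b5}
H_{j-1}\ge\theta^{j-1}d_{j-1}^{-3}\ \mbox{ if }|t|\le2\tau,\qquad\qquad cH_{j-1}\ge\theta^Nd^{3\kappa}\,a/\lambda(t).
\end{equation}
The first bound is the pulse of the parent, and it implies the second for $|t|\le2\tau$. If $\tau_{i+1}/2<|t|\le\tau_i/2$ with $1\le i\le j-2$, the ancestor of level $i$ contributes $\theta^id_i^{-3}=\theta^id_{i+1}^{3\kappa}a/\tau_{i+1}$. If $\tau_1/2<|t|\le a/2$, we use the second term in the pulse of level one. If $|t|>a/2$, we use $H_{j-1}\ge\frac12$.

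\begin{Lemma}\label{L4}
For each node $\alpha$ of level $j\ge1$ there are smooth $s_\alpha\ge-\frac12$, $\vq_\alpha$ and a continuous symmetric $\tn{P}_\alpha$, supported in $Z_\alpha$, with
\[
\partial_ts_\alpha+\Div\vq_\alpha=0,\qquad\partial_t\vq_\alpha+\Div\tn{P}_\alpha=0 .
\]
The functions $s_\alpha$, $\vq_\alpha$ vanish for $|x-x_\alpha|<3d_j/2$. Put $\sigma=1+s_\alpha$, $\vv=\vq_\alpha/\sigma$, and let $W$ be as in (\ref{b2}). Then
\begin{gather}
\tn{P}_\alpha-\sigma\vv\otimes\vv\ge\big(G_\alpha+\ep^{-1}W-c\theta H_{j-1}1_{Z_\alpha}\big)\I,\label{b6}\\
\int\big(|\tn{P}_\alpha|+\sigma|\vv|^2\big)\,{\rm d}x\le c\int\big(G_\alpha+\theta H_{j-1}1_{Z_\alpha}\big)\,{\rm d}x,\qquad \iint|\nabla\vv|^2\le c\,d_j^\kappa\,\tau_j .\label{b7}
\end{gather}
If $j=N+1$, then also $c\iint\sigma v_1^2\ge\theta^{2j}\tau_j$.
\end{Lemma}

\bProof
For $j=1$, take
\[
s_\alpha=Y\Delta[\chi(x/d)],\qquad \vq_\alpha=-\dot Y\nabla[\chi(x/d)],\qquad \tn{P}_\alpha=\ddot Y\chi(x/d)\,\I .
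\]
Since $a/d^2=a^{1/5}=d^{1/2}$, we have $|s_\alpha|+W\le cd^{1/2}$, and all claims follow. Now let $j\ge2$.

\emph{Step 1: Six blobs.} Put $e=d^{4/5}$ if $j\le N$, and $e=1$ if $j=N+1$. The number $K=(d_{j-1}/d)^3$ satisfies $K\le cd^{-3\kappa}$ and $eK^2\le c$. Define
\[
J=ad^2,\qquad M=J^2/e,\qquad \ell=d^{10\kappa}M/e,\qquad r_\infty=(2M\max\phi)^{1/3}.
\]
Each blob will have mass $M$ and a radius between $\ell$ and $r_\infty$. Its momentum and kinetic energy will be of order $J$ and $e$. Since $d^{5/2}\le a\le1$, we have $d^{-4}\le M\ell^{-3}\le d^{-19}$.

Let $r(t)=\ell\,(\lambda(t)/\tau)^k$, with $k$ chosen so that $r=r_\infty$ when $\lambda=a$. Then $0<k\le c$ and $\lambda|\dot r|+\lambda^2|\ddot r|\le cr$. Set
\[
y_i(t)=\Big(10d+\frac{k_0d^2}{M}Y(t)\Big)\ve_i,\qquad \sigma_i=\frac M{r^3}\,\phi\Big(\frac{x-y_i}r\Big),\qquad \vc{U}_i=\dot y_i+\frac{\dot r}r(x-y_i).
\]
A direct computation gives
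\[
\partial_t\sigma_i+\Div(\sigma_i\vc{U}_i)=0,\qquad \partial_t(\sigma_i\vc{U}_i)+\Div(\sigma_i\vc{U}_i\otimes\vc{U}_i)=\sigma_i\Big(\ddot y_i+\frac{\ddot r}r(x-y_i)\Big)=:\vf_i .
\]
The centres move only for $|t|\le\tau$, when $r=\ell\le ed$. They satisfy $|\dot y_i|\le c\theta^jJ/M$ and $|y_i-10d\ve_i|\le c\theta^jeKd\le d/2$. Also $r_\infty\le d/2$. In particular, the six supports are disjoint.

Let $\sigma_i^\infty(x)\le\frac12$ be the value of $\sigma_i$ for $|t|\ge a$, and let $\tn{K}_0$ be given by Lemma \ref{L3} with $\nu_i=\sigma_i/M$. We define
\begin{gather*}
s_\alpha=\sum_i(\sigma_i-\sigma_i^\infty),\qquad \vq_\alpha=\sum_i\sigma_i\vc{U}_i,\qquad \tn{P}_\alpha=\sum_i\sigma_i\vc{U}_i\otimes\vc{U}_i+b^+\tn{K}_0+\tn{K}[\vf,g],\\
\vf=\sum_i\vf_i+b^+\Div\tn{K}_0,\qquad g=\frac{d^{5\kappa}J}{\lambda}\,\omega(t/a)\sum_i\frac{\sigma_i}M .
\end{gather*}
Here Lemma \ref{L2} is used with radius $12d$. It applies because $\sum\ddot y_i=0$ and $y_i\times\ddot y_i=0$, so that $\vf$ is equilibrated. The equations and the support properties hold by construction.

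\emph{Step 2: The forces are small.} We claim that
\begin{equation}\label{b8}
\lambda M^\gamma r^{2-3\gamma}+r^2+\lambda r|\dot y_i|+Mr/\lambda\le c\,d^{10\kappa}J .
\end{equation}
First, $r^2\le r_\infty^2\le cJ(d/e)^{2/3}\le cJd^{2/15}$, and $\lambda r|\dot y_i|\le cJ\tau/e\le cJd^2$. The other two terms are constant multiples of powers of $\lambda$, so it suffices to check them at $\lambda=a$ and $\lambda=\tau$. At $\lambda=a$ they are bounded by $car_\infty^2$ and $Jd^2r_\infty/e$. At $\lambda=\tau$ we have $M\ell/\tau\le J(d/e)^3\le Jd^{3/5}$, and
\begin{equation}\label{b9}
\tau M^\gamma\ell^{2-3\gamma}\le cJ\,K\,d^{\,9-8\gamma}\,d^{-10\kappa(3\gamma-2)}\,e^{5\gamma-4}a^{4-4\gamma}\le cJ\,d^{80\kappa}\,e^{5\gamma-4}a^{4-4\gamma}.
\end{equation}
This is where the exponent $9/8$ enters. If $j\le N$, then $e\le a^{8/25}$, whence $e^{5\gamma-4}a^{4-4\gamma}\le1$ because $\gamma<17/15$. If $j=N+1$, then $a^{4-4\gamma}\le a^{-1}\le d^{-\kappa}$. This proves (\ref{b8}).

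Recall that $\sigma_i\ddot y_i=k_0d^2(b^+-b^-)\nu_i\ve_i$. On the support of $b^+$, Lemma \ref{L3} holds with $\delta\le ceK$. Using $eK^2\le c$, (\ref{b8}) and (\ref{b5}), we get on $Z_\alpha$, for small $a$,
\begin{equation}\label{b10}
d^{-2}\big(\|\vf\|_{L^1}+\|g\|_{L^1}\big)\le c\big(b^-+eKb^++d^{5\kappa}a/\lambda\big)\le c\theta H_{j-1}.
\end{equation}

\emph{Step 3: Proof of (\ref{b6}).} On the support of $\sigma_i$ we have $\sigma=1-\sigma_i^\infty+\sigma_i$ and $\vv=(\sigma_i/\sigma)\vc{U}_i$. Hence $\sigma\vv\otimes\vv\le\sigma_i\vc{U}_i\otimes\vc{U}_i$. From $|\nabla\phi|\le c\phi^{1-\kappa/19}$ and $Mr^{-3}\le d^{-19}$ we get $|\nabla(\sigma_i/\sigma)|\le cd^{-\kappa}/r$. Therefore
\begin{equation}\label{b11}
|\vv|+|\nabla\vv|\le c\,d^{-\kappa}\big(|\dot y_i|+|\dot r|\big)/r .
\end{equation}
By (\ref{b8}), $W\le cd^{9\kappa}J/(\lambda r^2)$. Moreover, $W$ vanishes for $|t|\ge a$ and outside the supports of the $\sigma_i$. On these supports, for $|t|\le a$, we have $c\,\tn{D}*g\ge d^{5\kappa}J(\lambda r^2)^{-1}\I$, because $\tn{D}*\phi$ is positive definite on $\Ov{B}_1$. Thus $\tn{D}*g\ge\ep^{-1}W\I$ for small $a$. Now (\ref{b6}) follows from Lemmas \ref{L2}, \ref{L3} and (\ref{b10}).

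\emph{Step 4: Energy and dissipation.} By (\ref{b8}),
\[
\int\sigma_i|\vc{U}_i|^2\,{\rm d}x\le cM(|\dot y_i|^2+\dot r^2)\le c\theta^je\,1_{\{|t|\le\tau\}}+cd^{3+10\kappa}a/\lambda .
\]
As $e\le c/K$, (\ref{b5}) bounds this by $c\theta d^3H_{j-1}$ on $Z_\alpha$. With Lemmas \ref{L2}, \ref{L3} and (\ref{b10}), we obtain the first part of (\ref{b7}). By (\ref{b11}),
\[
\iint|\nabla\vv|^2\le c\,d^{-2\kappa}\Big(\frac{\ell J^2\tau}{M^2}+|\log d|\,\Big(\frac{\ell^3}\tau+\frac{r_\infty^3}a\Big)\Big).
\]
Here $\ell J^2\tau/M^2=d^{10\kappa}\tau\le cd^{7\kappa}\tau_j$, and $\ell^3/\tau+r_\infty^3/a\le cM/a=c\tau_jd/e\le cd^{1/5}\tau_j$. This gives the second part.

Finally, let $j=N+1$. Then $\dot Y\ge\theta^ja/2$ for $2\tau_j\le t\le\tau_N/16$. For these $t$, since $\sigma_1^2/\sigma\ge\sigma_1-1$,
\[
\int\sigma v_1^2\,{\rm d}x\ge(M-|B_\ell|)|\dot y_1|^2\ge\theta^{2j}/c .
\]
\qed

To finish the proof of Proposition \ref{P1}, put
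\[
\sigma=1+\sum_\alpha s_\alpha,\qquad\sigma\vv=\sum_\alpha\vq_\alpha,\qquad\tn{K}=\sum_\alpha\tn{P}_\alpha-\sigma\vv\otimes\vv .
\]
The cylinders of all descendants of a node $\alpha$ of level $j$ lie in $\{|x-x_\alpha|<d_j\}$. Hence the pairs $(s_\alpha,\vq_\alpha)$ have disjoint supports, and the estimates of Lemma \ref{L4} can be summed. A point belongs to at most one cylinder of each level, so
\[
\tn{K}\ge\Big(H_{N+1}-\frac12+\ep^{-1}W-c(N+1)\theta H_{N+1}\Big)\I .
\]
For small $\theta$ this is (\ref{b2}). By (\ref{b4}) and (\ref{b7}), the first two quantities in (\ref{b3}) are at most $c\theta$ and $cd_1^\kappa$. The third is at least $c_0=\theta^{2N+2}/c$, which does not depend on $a$. Proposition \ref{P1} is proved.

\section{Weak solutions below the threshold}\label{c}

\subsection{Subsolutions}

A \emph{subsolution} is a triple $(\vr,\vu,\RR)$ on $\Ov{Q}_T$, with $\vr>0$ and $\vu$ smooth and $\RR$ continuous and positive definite, that satisfies the impermeability condition, (\ref{m3}), and (\ref{m4}) with $\Pi$ replaced by $\tilde\Pi=\Pi+\RR$. Its energy $\E(\tau)$ is given by (\ref{m5}) with $\tilde\Pi$ in place of $\Pi$, plus $\frac12\int_{\Omega_\tau}\tr\RR$.

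Adding $b(t)\I$ to $\RR$ does not affect (\ref{m4}). It changes $\E(\tau)$ by
\begin{equation}\label{c1}
\frac32|\Omega_\tau|\,b(\tau)+\int_0^\tau b(t)\frac{\rm d}{{\rm d}t}|\Omega_t|\,{\rm d}t .
\end{equation}
This Volterra operator is invertible on $C[0,T]$, and it maps $|\Omega_t|^{-5/3}$ to a positive constant.

We now construct a first subsolution. Let $\vu^*=\vc{V}+\big[\nabla\vc{X}\,(\vu_0-\vc{V}(0,\cdot))\big]\circ\vc{X}^{-1}$, and let $\vr$ solve the equation of continuity with this velocity. Let $\zeta(t,\cdot)\in C_c^\infty(\Omega_t)$ have unit integral and depend smoothly on $t$. Set
\[
\vm=\vr\vu=\vr\vu^*+{\rm curl}\,(\zeta\,\vc{c}(t)),\qquad \vc{a}(t)=|\Omega_t|^{-1}\frac{\rm d}{{\rm d}t}\int_{\Omega_t}\vr\vu^* .
\]
The added field is solenoidal, with zero mean and angular momentum $2\vc{c}$. So we may choose $\vc{c}$, with $\vc{c}(0)=0$, such that $\frac{\rm d}{{\rm d}t}\int_{\Omega_t}x\times\vm=\int_{\Omega_t}x\times\vc{a}$. By the transport theorem, $\vf=\partial_t\vm+\Div(\vm\otimes\vu)-\vc{a}$ is equilibrated in $\Omega_t$. Put
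\[
\RR=\tn{S}(\nabla\vu)-\mathcal{S}\vf+\big(b(t)-p(\vr)-\vc{a}\cdot x\big)\I .
\]
Here $\mathcal{S}$ is built from the Bogovskii operator of $\Omega_0$, carried to $\Omega_t$ by the Piola transform. It therefore depends continuously on $t$. We determine $b$ by the requirement $\E\equiv\E_0+\Lambda$. By (\ref{c1}), $\RR$ is positive definite for large $\Lambda$, and we have a subsolution.

We may also add to $\vm$ the field $\varsigma\,\xi(t)\vw(x)\in C_c^\infty(Q_T\cap\{t>T/2\})$, where $\varsigma\in[0,1]$ and $\vw\not\equiv0$ is solenoidal with zero angular momentum. This gives a family of distinct subsolutions with the same energy, which coincide for $t\le T/2$. Choose $\xi$ with $\xi(t_1)=0\ne\dot\xi(t_1)$ at some $t_1$. Then at most one of the pairs $(\vr,\vu)$ in the family satisfies the momentum equation at the time $t_1$.

\subsection{Reduction of the Reynolds stress}

\begin{Lemma}\label{L5}
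There is $c_1=c_1(\gamma)>0$ with the following property. For every subsolution $(\vr,\vu,\RR)$ and every $\delta>0$ there is a subsolution $(\vr',\vu',\RR')$ with the same energy $\E$ such that $\vu'-\vu$ is compactly supported in $Q_T$ and
\begin{gather}
\sup_t\big(\|\vr'-\vr\|_{L^\gamma}+\|\vm'-\vm\|_{L^1}\big)+\|\vu'-\vu\|_{L^2(H^1)}\le\delta,\label{c2}\\
\int_{Q_T}|\vm'\otimes\vu'-\vm\otimes\vu|\le2\int_{Q_T}\tr\RR,\qquad \int_{Q_T}\tr\RR'\le(1-c_1)\int_{Q_T}\tr\RR .\label{c3}
\end{gather}
If two subsolutions coincide for $t\le T/2$, the new ones may be chosen to do so as well.
\end{Lemma}

\bProof
\emph{Step 1: Cells.} Fix $(t_0,x_0)\in Q_T$, and let $\vr_*$, $\vu_*$, $\RR_*$ be the values of the subsolution there. Write $\RR_*=\vr_*EE^t$, where $E$ has orthogonal columns and the first is the longest. Then $\vr_*|E\xi|^2\ge\frac13\xi_1^2\tr\RR_*$. For small $L>0$, substitute
\[
t=t_0+Lt',\qquad x=x_0+Lt'\vu_*+LEx',
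\]
and use the unknowns $\vr/\vr_*$, $E^{-1}(\vu-\vu_*)$, $\vr_*^{-1}E^{-1}\RR E^{-t}$. The equations keep their form, with $p\I-\tn{S}$ replaced by $\tn{Z}=\vr_*^{-1}E^{-1}(p\I-\tn{S})E^{-t}$. We call $\{0\le t'\le1,\ |x'|\le8\}$ a \emph{cell}.

In Steps 1 to 3 we work in the new variables but keep the old letters. On the cell, $\vr-1$ and $\vu$ are $O(L)$ in every $C^k$, and $\RR\to\I$ as $L\to0$. Let $\Xi$ solve $\partial_t\Xi=\vu(t,\Xi)$, where $\Xi(0,\cdot)$ is the inverse of $x\mapsto(x_1,x_2,\int_0^{x_3}\vr(0,x_1,x_2,z)\,{\rm d}z)$. Then
\[
\vr(t,\Xi)\det\nabla\Xi=1,\qquad\Xi={\rm id}+O(L)\ \mbox{ in }C^2([0,1]\times\Ov{B}_1).
\]

\emph{Step 2: Inserting the building block.} Take $(\sigma,\vv,\tn{K})$ from Proposition \ref{P1}, with a small absolute constant $\vartheta$ to be fixed in Step 3. The symbol $o(1)$ refers to $\ep\to0$ at fixed $L$, uniformly in $t$. By (\ref{b2}) and (\ref{b3}), $\int W\,{\rm d}x\le c\ep$. Since $\int(\sigma-1)\,{\rm d}x=0$ and $\int\sigma|\vv|^2{\rm d}x\le\vartheta$, it follows that
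\begin{equation}\label{c4}
\|\sigma-1\|_{L^\gamma}+\|\sigma\vv\|_{L^1}=o(1).
\end{equation}
At the point $(t,\Xi(t,x))$, with $\sigma$, $\vv$, $\tn{K}$ and the derivatives of $\Xi$ evaluated at $(t,x)$, set
\[
\vr_1=\vr\sigma,\qquad\vu_1=\vu+\nabla\Xi\,\vv,\qquad\tn{P}_1=\vr_1\vu_1\otimes\vu_1-\vr\vu\otimes\vu+\vr\,\nabla\Xi\,\tn{K}\,\nabla\Xi^t .
\]
Changing variables in (\ref{b1}) as in Section \ref{uk}, we see that $(\vr_1,\vu_1)$ solves the equation of continuity and that
\[
\partial_t(\vm_1-\vm)+\Div\tn{P}_1=\vf_1:=\vr\Big((\sigma-1)\partial_t^2\Xi+2\sigma\vv\cdot\nabla\partial_t\Xi+(\sigma\vv\otimes\vv+\tn{K}):\nabla^2\Xi\Big).
\]
Thus $\|\vf_1\|_{L^1}\le cL$ and $\|\tn{P}_1\|_{L^1}\le c\vartheta+o(1)$. These perturbations are supported in $B_2$.

\emph{Step 3: Correcting the moments.} Let $\vps_1,\dots,\vps_{12}$ be a basis of the affine vector fields, the first nine being gradients and the last three rotations. Fix dual fields $\vw_k\in C_c^\infty(B_4\setminus\Ov{B}_2)$, the last three solenoidal. Put
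\[
\mu_k(t)=\int(\vm_1-\vm)\cdot\vps_k\,{\rm d}x,\qquad \vm'=\vm_1-\sum_{k\le12}\mu_k\vw_k,\qquad \vr'=\vr_1+\sum_{k\le9}\Big(\int_0^t\mu_k\Big)\Div\vw_k .
\]
By the equation of continuity, $\int_0^1\mu_k=0$ for $k\le9$. Hence $(\vr'-\vr,\vm'-\vm)$ is a compactly supported solution of that equation. Moreover, $\mu_k=o(1)$ and $|\dot\mu_k|\le c(\vartheta+L)+o(1)$.

Since $\vm'-\vm$ is orthogonal to all affine fields, $\vf=\partial_t(\vm'-\vm)+\Div\tn{P}_1$ is equilibrated. Also $\|\vf\|_{L^1}\le c(\vartheta+L)+o(1)$. We fix $\vartheta$ so that Lemma \ref{L2}, with $d=4$, gives $\tn{K}[\vf,0]\ge-\frac1{10}\I$ for small $L$ and $\ep$. We define $\RR'$ by
\[
\tilde\Pi'=\tilde\Pi+\tn{P}_1+\tn{K}[\vf,0].
\]
Then the momentum equation holds. Testing it with linear fields gives
\begin{equation}\label{c5}
\int(\tilde\Pi'-\tilde\Pi)\,{\rm d}x=0\qquad\mbox{for every }t .
\end{equation}
This remains true in the original variables, as $\vr'-\vr$ and $\vm'-\vm$ have zero mean.

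On $\Xi(t,B_1)$ we have
\[
\RR'=\RR+\vr\nabla\Xi\,\tn{K}\,\nabla\Xi^t+\tn{K}[\vf,0]-(\tn{Z}'-\tn{Z}).
\]
By (\ref{m0}), $\tn{Z}'-\tn{Z}\le(\frac1{20}+CW)\I$ with $C$ independent of $\ep$. Elsewhere, $\RR'=\RR+\tn{K}[\vf,0]+o(1)$. So (\ref{b2}) gives $\RR'\ge\frac14\RR$, if first $L$ and then $\ep$ are small.

\emph{Step 4: Covering.} We return to the original variables. By (\ref{b3}) and the choice of $E$, for small $L$ and $\ep$,
\[
\int_{\rm cell}\vr'|\vu'-\vu|^2\ge4c_1\int_{\rm cell}\tr\RR,
\]
where $c_1>0$ depends only on $c_0$. By Vitali's theorem, finitely many disjoint small cells in $Q_T\setminus\{t=T/2\}$ carry half of $\int_{Q_T}\tr\RR$. We perturb the subsolution in each of them. Then (\ref{c2}) holds for small $\ep$, by (\ref{c4}) and (\ref{b3}).

Since $\vu$ is bounded,
\[
\vm'\otimes\vu'-\vm\otimes\vu=\vr'(\vu'-\vu)\otimes(\vu'-\vu)+o(1)\quad\mbox{in }L^1(\Omega_t).
\]
Taking the trace in (\ref{c5}), we find
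\[
\int_{\Omega_t}\tr\RR'=\int_{\Omega_t}\tr\RR-\int_{\Omega_t}\vr'|\vu'-\vu|^2+o(1).
\]
This proves (\ref{c3}), with a margin independent of $\ep$.

The perturbation has compact support, so its momentum equation may be tested with $\vc{V}$. Hence the terms of $\E'-\E$ that contain $\vc{V}$ cancel. The remaining terms sum to $o(1)$, by (\ref{c5}), (\ref{c4}) and (\ref{b3}). By (\ref{c1}), we restore $\E'=\E$ by adding $b(t)\I$ with $b=o(1)$. This keeps $\RR'$ positive definite and preserves (\ref{c3}).

For the last assertion, use the same $\ep$ and the same cells in $\{t<T/2\}$ for both subsolutions, and note that $b(t)$ depends only on the past.
\qed

\subsection{Proof of Theorem \ref{T2}}

Start from any member of the family of subsolutions constructed above. Apply Lemma \ref{L5} repeatedly, with $2^{-k}\delta$ in the $k$-th step. By (\ref{c2}),
\[
\vr_k\to\vr\ \mbox{ in }C([0,T];L^\gamma),\qquad \vm_k\to\vm\ \mbox{ in }C([0,T];L^1),\qquad\vu_k\to\vu\ \mbox{ in }L^2(0,T;H^1).
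\]
By (\ref{c3}), $\RR_k\to0$ in $L^1(Q_T)$, and $\vm_k\otimes\vu_k$ converges in $L^1(Q_T)$. Convergence almost everywhere along a subsequence shows that $\vm=\vr\vu$ and that the last limit is $\vr\vu\otimes\vu$. So every term in (\ref{m3}) and (\ref{m4}) converges strongly, and $\E(\tau)=\E_0+\Lambda$ for a.a. $\tau$.

All terms of (\ref{m5}) other than the kinetic energy are bounded uniformly in $\tau$ and in $\delta\le1$. Hence so is the kinetic energy, and (\ref{m2}) holds uniformly in $\delta$. We have obtained a weak solution within distance $\delta$ of the initial subsolution, in the sense of (\ref{c2}).

Since the family is infinite and $\delta$ is arbitrary, (i) follows. Running the iteration simultaneously for two members of the family gives (ii). Starting from a member that violates the momentum equation at $t_1$, and letting $\delta\to0$, gives (iii). Theorem \ref{T2} is proved.

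\section{Discussion}\label{d}

Theorems \ref{T1} and \ref{T2} settle the question of weak sequential stability under the energy bounds for every $\gamma>1$ except $\gamma=9/8$. For the same exponents, they give global weak solutions with bounded energy for all smooth compatible data without vacuum. The choice $\vc{V}=0$ is allowed, so both results cover fixed domains.

Two problems remain open. The first is the exponent $\gamma=9/8$ itself, at which both Lemma \ref{L1} and estimate (\ref{b9}) lose their margin. The second is existence, for $\gamma<9/8$, of a solution with arbitrary prescribed finite energy data that satisfies the energy inequality \emph{from the initial time}. Theorem \ref{T2} does not provide this, because its solutions gain the energy $\Lambda$ at $t=0$. Part (iii) shows, however, that such a result cannot come from a compactness theorem based only on the equations and the energy bounds.

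\end{document}
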